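\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VC}{\mathcal{V}}
\newcommand{\WC}{\mathcal{W}}
\newcommand{\UC}{\mathcal{U}}
\newcommand{\XC}{\mathcal{X}}
\newcommand{\ZC}{\mathcal{Z}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\norm}[1]{\lVert #1\rVert_\infty}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\linh}{span}
\DeclareMathOperator{\poly}{poly}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{example}{Example}

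\begin{document}

\title{On Delta-modular Integer Programs with\\ Nearly Totally Unimodular Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the integer program $\max\{c^\top x \colon Ax\le b,\ x\in\ZZ^n\}$, where all subdeterminants of $A$ are at most $\Delta$ in absolute value, and $A$ becomes totally unimodular after deleting $k$ rows and $k$ columns. For all fixed $\Delta$ and $k$, we prove that:
\begin{enumerate}
\item Feasibility can be decided in randomized polynomial time, and an optimal solution can be found in randomized time polynomial in the input size and $\norm{c}$;
\item For arbitrary $c$, the gap to the linear relaxation admits a fully polynomial randomized approximation scheme;
\item For arbitrary $c$, exact optimization reduces in deterministic polynomial time to the case in which the totally unimodular part is a network matrix.
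\end{enumerate}
Earlier work on this class handled the basic blocks of Seymour's decomposition and their $1$- and $2$-sums, and left $3$-sums open. We handle $3$-sums by finding, on each piece of the decomposition, a regular subspace on which the extra rows depend only on the boundary values. Every circuit lies in these subspaces on all but $4k\Delta$ pieces. The pieces are then replaced by planar networks, using the positive tropical Grassmannian.
\end{abstract}

\tableofcontents

\section{Introduction}

For $A\in\ZZ^{m\times n}$, $b\in\ZZ^m$ and $c\in\ZZ^n$, we study the integer linear program
\begin{equation}\label{eq:ILP}\tag{ILP}
\max\{c^\top x\colon Ax\le b,\ x\in\ZZ^n\}.
\end{equation}
The matrix $A$ is \emph{totally $\Delta$-modular} if all its subdeterminants have absolute value at most $\Delta$. Bludov et al.~\cite{Bludov} show that a bound on subdeterminants controls the number of vertices of a polyhedron, its diameter, and the cost of counting its integer points. Their counting algorithm is exponential in $n$. The central question in the area is Shevchenko's conjecture~\cite{Shevchenko} that \eqref{eq:ILP} is solvable in polynomial time for every fixed $\Delta$. It holds for $\Delta\le2$~\cite{AWZ} and is open for all $\Delta\ge3$ (see~\cite{Bludov,FGH}).

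Call $A$ \emph{$k$-nearly totally unimodular} if it becomes totally unimodular (TU) after deleting at most $k$ rows and at most $k$ columns. Without a bound on subdeterminants, such programs are strongly NP-hard, since they include the densest $k$-subgraph problem. Aprile et al.~\cite{Aprile} posed the conjecture for this class. They proved it when the TU part is the transpose of a network matrix, and they removed $1$- and $2$-separations from a general TU part. They left two problems open: $3$-separations and network matrices.

We solve the first problem completely. This gives the following theorem for the whole class (the proof is given in Section~\ref{sec:final}).

\begin{theorem}\label{th:main}
Fix $k$ and $\Delta$. There is a randomized algorithm that solves \eqref{eq:ILP}, for every totally $\Delta$-modular and $k$-nearly totally unimodular matrix $A$, in time polynomial in the input size and $\norm{c}$. In particular, feasibility can be decided in randomized polynomial time.
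\end{theorem}

Theorem~\ref{th:main} follows from a reduction that is deterministic and allows $c$ to be written in binary. A \emph{constrained circulation problem} asks for a minimum-cost integer circulation in a digraph, subject to capacities and to a fixed number of extra integer equations. The left-hand side of each equation must be at most $\Delta$ in absolute value on the unit flow along any cycle of the underlying undirected graph.

\begin{theorem}\label{th:reduction}
Fix $k$ and $\Delta$. For totally $\Delta$-modular and $k$-nearly totally unimodular matrices, \eqref{eq:ILP} can be solved in deterministic polynomial time with an oracle for constrained circulation problems with $k$ equations. The costs passed to the oracle are integers bounded by $\poly(n,m)\cdot(1+\norm{c})$.
\end{theorem}

We do not obtain an exact polynomial algorithm for arbitrary binary objectives. Constrained circulation problems are themselves nearly totally unimodular programs with bounded subdeterminants (see Appendix~\ref{app:base}). So Theorem~\ref{th:reduction} shows that the remaining part of the conjecture for this class is \emph{equivalent} to its network case.

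\subsection{Algorithmic Implications}

For arbitrary objectives we get the following (the proof is given in Appendix~\ref{app:gap}).

\begin{corollary}\label{cor:gap}
In the setting of Theorem~\ref{th:main}, suppose that \eqref{eq:ILP} has an optimal solution. Let $\lambda$ be the value of the linear relaxation, and let $\lambda-\gamma$ be the value of \eqref{eq:ILP}. For every $\varepsilon>0$, a feasible integer point $x$ with
\[
\lambda-c^\top x\le(1+\varepsilon)\gamma
\]
can be found in randomized time polynomial in the input size and $1/\varepsilon$. An optimal solution can be found in randomized time polynomial in the input size and $\gamma$.
\end{corollary}

\subsection{Outline of the Proof}

By a proximity theorem of~\cite{Aprile}, we may look for a solution that is a sum of boundedly many circuits of the TU part. Call the values of the extra rows on a vector its \emph{weight}. Every circuit has weight at most $\Delta$. Seymour's theorem presents the TU part as a center with pieces attached by $2$- and $3$-sums.

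For $2$-sums, a circuit can cross only a few pieces that contain a circuit of nonzero weight. Otherwise, rerouting it inside these pieces would make its weight large. For $3$-sums this fails.

\begin{example}\label{ex:wheel}
Take a cycle $v_0,a_1,b_1,v_1,a_2,b_2,\dots,v_s=v_0$, and add arcs from all $a_j$ and $b_j$ to a new vertex $w$. Give the arcs $a_jw$ weight $1$ and all other arcs weight $0$. Every cycle has weight $0$ or $\pm1$. The five arcs incident with $a_j$ or $b_j$ form a piece attached at $v_{j-1},v_j,w$, and this piece contains a triangle of nonzero weight. Nevertheless, the initial cycle crosses all $s$ pieces.
\end{example}

A piece attached by a $3$-sum can be crossed in three directions. We show that the behavior of Example~\ref{ex:wheel} is possible in at most one of them, and that the crossings in this direction span a regular subspace (Section~\ref{sec:linear}). After guessing a few exceptional pieces, the weight of each other piece is therefore a linear function of its boundary values, and its cost is a discrete convex function of them. Every such cost function is realized by a planar network (Section~\ref{sec:planar}). Planar networks can be attached to a graphic or a cographic center without changing its type.

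\subsection{Complexity Model Assumptions}

Running times count bit operations. The numbers $k,\Delta\ge1$ are constants, and the degrees of the polynomials may depend on them. Our randomized algorithms output only feasible points, and they succeed with probability at least $1/2$. Randomness is used only to find bipartite perfect matchings of a prescribed weight.

\subsection{Related Work}

Fiorini et al.~\cite{FJWY} proved the conjecture for matrices with two nonzero entries per row or per column; see~\cite{Kober,McFarland} for extensions. Programs with few equations and bounded entries~\cite{EW} are nearly totally unimodular, with only variable bounds in the TU part. When the TU part is a network matrix, Theorem~\ref{th:main} follows from exact matching~\cite{MVV,CGM}.

The algorithms of~\cite{AWZ,NSZ,NNSZ} pass through $3$-sums by replacing one side with a small gadget. They handle a TU system with an extra constraint in a group of order at most $4$. We follow this scheme, with different gadgets. Decompositions whose cographic nodes are attached only at vertices of degree three appear in~\cite{DK,AF}, and star decompositions appear in~\cite{AF}. The closest work is~\cite{Aprile}. We use its proximity theorem and its algorithm for the cographic case as black boxes.

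\section{Preliminaries}\label{sec:prelim}

Let $\VC\subseteq\RR^E$ be a linear subspace. For $y\in\VC$, let $\LC(y)$ be the space of vectors of $\VC$ supported in $\supp y$. The vector $y$ is \emph{elementary} if $\dim\LC(y)=1$. The space $\VC$ is \emph{regular} if every elementary vector is a multiple of a $\{0,\pm1\}$-vector. These $\{0,\pm1\}$-vectors are its \emph{circuits}. Regular spaces are exactly the kernels of TU matrices. We use the following standard facts~\cite{Schrijver,Oxley}.
\begin{itemize}
\item Regularity is preserved by deleting, duplicating or negating a coordinate, and by requiring a coordinate to be zero.
\item Every $y\in\VC$ is a nonnegative combination of circuits \emph{conformal} to $y$, meaning that their nonzero entries have the signs of the corresponding entries of $y$. If $y$ is integral, the coefficients can be chosen integral.
\item Separable convex piecewise linear functions with integer breakpoints can be minimized over the integer points of $\VC$ by linear programming, also when some coordinates are fixed to integers.
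\item A \emph{basis} is a set $B\subseteq E$ such that the projection $\VC\to\RR^B$ is bijective. The preimages of the unit vectors are circuits, and they generate $\VC\cap\ZZ^E$.
\end{itemize}
The \emph{components} of $\VC$ are the summands of its finest direct sum decomposition along a partition of $E$. The space is \emph{connected} if it has one component. The \emph{flow space} of a digraph consists of its circulations. Its \emph{tension space} consists of the vectors of potential differences along the arcs. Both are regular.

The next elementary lemma is proved in Appendix~\ref{app:span}.

\begin{lemma}\label{lm:span}
Let $\VC$ be a connected regular space.
\begin{enumerate}
\item If $t$ is a nonzero linear form on $\VC$, then the circuits $z$ with $t(z)\ne0$ span $\VC$.
\item If $\beta$ maps $\VC$ linearly onto a plane, and $D_1,D_2$ are two lines through the origin in this plane, then some circuit $z$ has $\beta z\notin D_1\cup D_2$.
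\end{enumerate}
\end{lemma}

Following~\cite{Aprile}, we work with the following form of the program.

\begin{problem}\label{pr:main}
We are given a regular space $\VC\subseteq\RR^E$, vectors $p,l,u\in\ZZ^E$ and $g\in\ZZ^k$, and a matrix $\Psi\in\ZZ^{k\times E}$ with $\norm{\Psi z}\le\Delta$ for every circuit $z$ of $\VC$. Solve
\[
\min\{p^\top y\colon y\in\VC\cap\ZZ^E,\ \Psi y=g,\ l\le y\le u\}.
\]
\end{problem}

\begin{proposition}[Aprile et al.~{\cite[Section~2.3]{Aprile}}]\label{prop:prox}
There are a constant $K=K(k,\Delta)\ge1$ and a polynomial algorithm with the following property. Given an instance of Problem~\ref{pr:main}, the algorithm either reports infeasibility or finds $y^0\in\VC\cap\ZZ^E$ with $l\le y^0\le u$. In the latter case, if the instance is feasible, some optimal solution is the sum of $y^0$ and at most $K$ circuits of $\VC$.
\end{proposition}

The two base cases follow from~\cite{Aprile} and~\cite{MVV}. We give the short derivations in Appendix~\ref{app:base}.

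\begin{proposition}\label{prop:base}
If $\VC$ is a tension space, Problem~\ref{pr:main} can be solved in polynomial time. If $\VC$ is a flow space, it can be solved in randomized time polynomial in the input size and $\norm{p}$.
\end{proposition}

Finally, we state Seymour's theorem in the form we need. A finite system of linear forms is \emph{unimodular} if the space of its value vectors is regular. A \emph{splitting of order $d$} is a pair of proper subspaces of the span of the system such that each is spanned by some of the forms, every form lies in one of them, and their intersection has dimension $d$. In matroid language, it is a vertical $(d+1)$-separation.

\begin{theorem}[Seymour~\cite{Seymour}; see also~\cite{Schrijver,Oxley}]\label{th:seymour}
Consider a unimodular system with no splitting of order $0$.
\begin{enumerate}
\item If a splitting has minimum order and this order is $d\in\{1,2\}$, then the intersection of its subspaces is spanned by $d+1$ forms with zero sum whose addition keeps the system unimodular.
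\item If there is no splitting of order at most $2$, then the simple matroid of the system is graphic, cographic, or $R_{10}$. The last matroid has rank $5$ and no triangles.
\end{enumerate}
\end{theorem}

Part~1 says that the summands of the corresponding $2$- or $3$-sum are regular, and that so is their generalized parallel connection. If one side is a triad, the $3$-sum is a $Y$--$\Delta$ exchange. Unimodular representations are unique up to signs, so in the graphic and cographic cases the forms are, up to sign, the coordinates of a tension space and of a flow space, respectively. The splittings, the added forms and the graphs can all be found in polynomial time~\cite[Chapter~20]{Schrijver}.

\section{Pieces and Stars}\label{sec:stars}

\subsection{Pieces and Their Gluing}

For $r\in\{2,3\}$, let $\HC_r=\{\xi\in\RR^r\colon\sum_i\xi_i=0\}$. A \emph{root} is a vector $e_i-e_j\in\HC_r$ with $i\ne j$. A \emph{direction} is a line spanned by a root. Thus $\HC_2$ has one direction and $\HC_3$ has three.

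\begin{definition}
An \emph{$r$-piece} is a pair $(\VC,\beta)$, where $\VC\subseteq\RR^Y$ is a subspace and $\beta\colon\VC\to\HC_r$ is a linear map whose graph $\{(y,\beta y)\colon y\in\VC\}$ is regular. We call $\beta y$ the \emph{boundary} of $y$. The piece is \emph{tight} if $\beta$ maps every component of $\VC$ onto $\HC_r$.
\end{definition}

If $y$ is a circuit of $\VC$, then $(y,\beta y)$ is elementary in the graph of $\beta$, so $\beta y$ is zero or a root. For a direction $D$, the pair $(\beta^{-1}(D),\beta)$ is again a piece.

\begin{definition}
An \emph{atom} is a circuit of $\VC$ with nonzero boundary. A \emph{link} is a circuit of some $\beta^{-1}(D)$ with nonzero boundary. We write $\VC^D$ for the span of the atoms with boundary in $D$, and $\overline{\VC}{}^D$ for the span of the links with boundary in $D$.
\end{definition}

Equivalently, $y\in\VC$ is a link if $\beta y$ is a root and $\beta$ is injective on $\LC(y)$. Atoms are the links with $\dim\LC(y)=1$. Every other link has $\beta\LC(y)=\HC_3$. Note that
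\begin{equation}\label{eq:diff}
\VC^D\cap\ker\beta\ \text{ is spanned by differences of atoms with equal boundaries in $D$,}
\end{equation}
and the same holds for $\overline{\VC}{}^D$ and links.

\begin{lemma}\label{lm:tight}
Let $(\VC,\beta)$ be a tight $r$-piece.
\begin{enumerate}
\item Every root is the boundary of an atom.
\item If $r=2$, then $\VC=\VC^D$. If $r=3$ and $D\ne D'$, then $\VC=\VC^D+\VC^{D'}$, and hence
$\ker\beta=(\VC^D\cap\ker\beta)+(\VC^{D'}\cap\ker\beta)$.
\item The pair $(\overline{\VC}{}^D,\beta)$ is a piece.
\end{enumerate}
These atoms and the spaces $\overline{\VC}{}^D$ can be computed in polynomial time.
\end{lemma}

\begin{proof}
For Part~2, choose a coordinate $t$ of $\beta$; if $r=3$, choose the one that vanishes on the third direction. Apply Lemma~\ref{lm:span}(1) to $t$ in each component. Part~1 follows from this if $r=2$, and from Lemma~\ref{lm:span}(2) if $r=3$. By Lemma~\ref{lm:span}(1) again, $\overline{\VC}{}^D$ is the sum of the components of $\beta^{-1}(D)$ on which $\beta\ne0$. This gives Part~3. The proof of Lemma~\ref{lm:span} is constructive.
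\end{proof}

Let $(\VC_j,\beta_j)$ be $r_j$-pieces on disjoint sets $Y_j$, and let $\WC\subseteq\bigoplus_j\HC_{r_j}$ be a regular space. For $y=(y_j)\in\bigoplus_j\VC_j$, put $\omega(y)=(\beta_jy_j)$. The \emph{gluing} of the pieces to the \emph{center} $\WC$ is
\[
\VC=\Bigl\{y\in\bigoplus_j\VC_j\colon\omega(y)\in\WC\Bigr\}.
\]

\begin{lemma}\label{lm:glue}
\begin{enumerate}
\item The space $\{(y,\omega(y))\colon y\in\VC\}$ is regular. The same holds if $\WC$ has further coordinates and we retain them.
\item Let $y\in\VC$ and $\omega(y)\ne0$. Then $y$ is a circuit if and only if every nonzero $y_j$ is a link and $\WC\cap\bigoplus_j\beta_j\LC(y_j)$ is a line.
\end{enumerate}
\end{lemma}

\begin{proof}
For Part~1, it suffices to glue one piece at a time. Take a nonzero vector of the glued space, with boundary $\xi$ at this piece. We find a nonzero $\{0,\pm1\}$-vector of the glued space conformal to it, which proves regularity. Decompose its part in the center and its part in the graph of the piece into conformal circuits. If $\xi=0$, any of these circuits can be extended by zeros. If $\xi\ne0$, there are one or two roots conformal to $\xi$, and each occurs in both decompositions. Glue two circuits with the same root.

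For Part~2, suppose that $y$ is a circuit. A vector of $\LC(y_j)\cap\ker\beta_j$ belongs to $\VC$, so it is a multiple of $y$. It is zero because $\omega(y)\ne0$. By Part~1, $\omega(y)$ is a $\{0,\pm1\}$-vector. Hence every nonzero $y_j$ is a link. Finally, whenever all nonzero $y_j$ are links, $y$ is a $\{0,\pm1\}$-vector and $\omega$ maps $\LC(y)$ bijectively onto $\WC\cap\bigoplus_j\beta_j\LC(y_j)$.
\end{proof}

\subsection{Star Decompositions}

Let $N$ be a finite set, and give each $r$-piece an ordered list of $r$ distinct \emph{terminals} in $N$. We assume that every element of $N$ is a terminal. We use two types of centers.
\begin{itemize}
\item The center of \emph{flow type} consists of all $(\xi_j)$ with $\sum_j\xi_j=0$, where $\xi_j$ is viewed as a vector of $\RR^N$ supported on the terminals of piece $j$.
\item The center of \emph{tension type} consists of all $(\xi_j)$ induced by potentials $\pi\in\RR^N$. Here $\xi_j=(\pi_a-\pi_b,\pi_b-\pi_a)$ for terminals $a,b$, and $\xi_j=(\pi_b-\pi_c,\pi_c-\pi_a,\pi_a-\pi_b)$ for terminals $a,b,c$.
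\end{itemize}
Up to duplicating and negating coordinates, these are a flow space and a tension space, so they are regular.

\begin{definition}
A \emph{star} is a gluing of tight pieces with the following two properties. First, no nonzero vector of $\WC$ is supported in a single summand $\HC_{r_j}$. Second, $\WC$ is of flow type, of tension type, or \emph{small}, where small means that $\dim\WC=5$ and all pieces are $2$-pieces.
\end{definition}

\begin{proposition}\label{prop:star}
The following representations can be found in polynomial time.
\begin{enumerate}
\item Every connected regular space $\VC\subseteq\RR^E$ with $|E|\ge2$ is a star with $|Y_j|\le|E|/2$ for all $j$.
\item The graph of every tight $3$-piece on $Y$ is a star in which the three boundary coordinates form one piece, and every other piece lies on a proper subset of $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
In Part~2, let $T$ be the set of boundary coordinates, let $E=Y\cup T$, and let $\VC$ denote the graph. It is connected, because each component of the piece shares a circuit with each coordinate in $T$.

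{\bf 1. The invariant.} View the elements of $E$ as linear forms on $\VC$, and put $G(X)=\linh X\cap\linh(E\setminus X)$. We maintain a partition $E=\bigcup_jY_j$ and tuples $P_j$ of forms with the following properties: $\dim G(Y_j)\in\{1,2\}$; the tuple $P_j$ spans $G(Y_j)$, has $\dim G(Y_j)+1$ members, and sums to zero; and $E\cup\bigcup_jP_j$ is unimodular. We start with singletons $\{e\}$ and tuples $(e,-e)$. In Part~2, the set $T$ is instead a single part, with tuple $T$.

Let $\VC_j$ be the projection of $\VC$ to $Y_j$, let $\beta_j$ evaluate $P_j$, and let $\WC=\omega(\VC)$. A vector of $\VC_j$ annihilated by $G(Y_j)$ extends by zeros to a vector of $\VC$. So $\VC$ is the gluing of these pieces to $\WC$.

For a set $J$ of parts with complement $\bar J$, put $S_J=\sum_{j\in J}G(Y_j)$. If $\sum_ja_j=0$ with $a_j\in\linh Y_j$, then each $a_j$ lies in $G(Y_j)$. Therefore
\begin{equation}\label{eq:guts}
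G\Bigl(\bigcup_{j\in J}Y_j\Bigr)=S_J\cap S_{\bar J}.
\end{equation}
In particular, each $P_j$ is spanned by the other tuples. So no nonzero vector of $\WC$ is supported in a single summand.

{\bf 2. Merging.} Let $P=\bigcup_jP_j$. In any splitting of $P$, each tuple lies in one of the two subspaces. So there is a splitting $(S_J,S_{\bar J})$ of no larger order. By~\eqref{eq:guts}, its order is positive and $|J|,|\bar J|\ge2$. We choose $J$ by one of two rules.
\begin{itemize}
\item If $P$ has a splitting of order at most $2$, take a splitting $(S_J,S_{\bar J})$ of minimum order. Theorem~\ref{th:seymour}(1) gives a tuple spanning $S_J\cap S_{\bar J}$.
\item Otherwise, if $\dim\linh P\ge3$ and two triples span the same plane, let $J$ consist of these two parts. Then $S_{\bar J}=\linh P$, so $|\bar J|\ge2$, and either triple spans $S_J\cap S_{\bar J}$.
\end{itemize}
Merge all parts on one side, and give the new part this tuple. In Part~1 merge the side with fewer coordinates, and in Part~2 merge the side not containing $T$. The invariant is preserved by~\eqref{eq:guts} and Lemma~\ref{lm:glue}(1). The size conditions are preserved, and the number of parts decreases.

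{\bf 3. The center.} When neither rule applies, use Theorem~\ref{th:seymour}(2). The matroid $R_{10}$ gives a small center, and a graphic matroid gives a center of tension type.

Otherwise the forms of $P$ are arc flows in a $3$-connected graph, and each triple is a $3$-edge cut. If both sides of this cut contained cycles, there would be a splitting of order $2$. So one side is a tree. Since all degrees are at least three, it is a single vertex. By the second rule, different triples belong to different vertices. Subdivide the arcs so that every piece has its own arc or its own three arcs. Conservation at the vertices not belonging to triples then describes a center of flow type, after changing the signs of some $\beta_j$.

{\bf 4. Tightness.} No $\beta_j$ vanishes on a component of $\VC_j$, because $\VC$ is connected. So all $2$-pieces are tight. In a $3$-piece with terminals $v_1,v_2,v_3$, each component is mapped onto $\HC_3$ or onto a direction. Group the components accordingly into at most one tight $3$-piece and at most three tight $2$-pieces. Their boundaries add up to the old boundary.

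For flow type, attach the new pieces to the corresponding old terminals. For tension type, attach the new $3$-piece to new vertices $v_1',v_2',v_3'$. Then join $v_i$ to $v_i'$ by the $2$-piece whose direction is produced by changing $\pi_{v_i}$. If one of these four pieces is absent, identify its terminals. The type of the center and the condition on single summands are preserved.
\end{proof}

\section{Making the Weights Linear}\label{sec:linear}

\subsection{The Span of the Atoms in One Direction}

The following proposition is the main structural step. It will allow us to optimize over $\VC^D$ by linear programming.

\begin{proposition}\label{prop:atoms}
Let $(\VC,\beta)$ be a tight piece and let $D$ be a direction. Then $(\VC^D,\beta)$ is a piece, and it can be computed in polynomial time.
\end{proposition}

\begin{proof}
For a $2$-piece, $\VC^D=\VC$. For a $3$-piece on $Y$ we use induction on $|Y|$. Take the star of Proposition~\ref{prop:star}(2). Let the boundary coordinates form piece $0$, with terminals $u_1,u_2,u_3$. The center $\WC$ is of flow type or of tension type. Its summand $0$ is determined by the others, and $\VC$ is the gluing of the pieces $j\ge1$ to the projection $\WC'$ of $\WC$ that omits this summand.

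{\bf 1. A graph model.} Define a graph $\Gamma$ as follows. Each $2$-piece becomes an edge between its terminals. Each $3$-piece $j\ge1$ becomes a triangle on its terminals for flow type. For tension type, it becomes a new vertex $o_j$ joined to its terminals. Let $\XC$ be the space of flows on $\Gamma$ that are conserved outside $u_1,u_2,u_3$, or the tension space of $\Gamma$, respectively.

The space $\XC$ is also a gluing to $\WC'$, so $\beta$ is defined on it. Each of its $3$-pieces is $\RR^3$, with the unit vectors mapped to roots of the three directions. Such a piece has exactly two links for each root: one uses a single edge, and the other uses the remaining two edges. Let $\mathcal C$ be the set of circuits $x$ of $\XC$ with $0\ne\beta x\in D$. Lemma~\ref{lm:glue}(2) gives two facts.
\begin{itemize}
\item[(a)] Take an atom of $\VC$ with boundary in $D$. Replace its atoms by one-edge links and its other links by two-edge links, keeping all boundaries. The result belongs to $\mathcal C$.
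\item[(b)] Take a member of $\mathcal C$. Replace its one-edge links by arbitrary atoms and its two-edge links by arbitrary links, keeping all boundaries. The result is an atom of $\VC$ with boundary in $D$. Such replacements exist by Lemma~\ref{lm:tight}(1).
\end{itemize}
Let $\XC^D=\linh\mathcal C$, and let $\WC^D\subseteq\WC$ be its image. We next compute these spaces and show that $\WC^D$ is regular.

{\bf 2. Flow type.} Number the terminals so that, up to sign, $\mathcal C$ consists of the unit flows along $u_1$--$u_2$ paths in $\Gamma-u_3$. Let $\Gamma'$ be the union of these paths. Together with an extra edge $u_1u_2$, it is a block of $\Gamma-u_3$ with that edge added. By Lemma~\ref{lm:span}(1), $\XC^D$ consists of all $u_1$--$u_2$ flows on $\Gamma'$. The block contains none, one, or all of the edges of each triangle. Hence $\WC^D$ is obtained from $\WC$ by requiring some coordinates to be zero, and it is regular.

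{\bf 3. Tension type.} Let $\Gamma^+$ be $\Gamma$ with a further vertex $o_0$ joined to $u_1,u_2,u_3$. We claim that $\Gamma^+$ is $2$-connected. If it were disconnected or had a cut vertex in $N$, the graph of $\beta$ would be disconnected. If some $o_j$ were a cut vertex, the indicator of a component of $\Gamma^+-o_j$ would give a nonzero vector of $\WC$ supported in summand $j$. This proves the claim.

Call a vertex set $S$ of $\Gamma$ \emph{admissible} if $u_3\in S$, $u_1,u_2\notin S$, and both $S$ and its complement induce connected subgraphs of $\Gamma$. Number the terminals so that, up to sign, $\mathcal C$ consists of the tensions of the indicators of admissible sets. Let $N_0$ be the union of all admissible sets. Since $\Gamma$ is connected, a vertex $v$ belongs to $N_0$ if and only if $\Gamma$ has disjoint $u_3$--$v$ and $u_1$--$u_2$ paths. This can be tested in polynomial time~\cite{SeymourPaths}.

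Let $S$ be admissible, and contract all other vertices of $\Gamma^+$ to one vertex $o$. The resulting graph has no cut vertex, and it contains the edge $u_3o$. So it has an $st$-numbering $u_3=v_1,\dots,v_q,o$, in which every initial and every final segment is connected~\cite{LEC}. All sets $\{v_1,\dots,v_i\}$ are then admissible. Taking differences gives the indicator of each vertex of $S$. Thus $\XC^D$ consists of the tensions of all potentials vanishing outside $N_0$. Hence $\WC^D$ is the tension space obtained by identifying the terminals outside $N_0$, and it is regular.

{\bf 4. Lifting to $\VC$.} For $j\ge1$, the projection of $\WC^D$ to summand $j$ is spanned by roots. Define
\[
\ZC_j=\begin{cases}
\{0\}&\text{if this projection is zero},\\
\VC_j&\text{if it is a plane},\\
\overline{\VC}{}_j^{D'}&\text{if it is a line $D'$ and some member of $\mathcal C$ has a two-edge link at $j$},\\
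\VC_j^{D'}&\text{if it is a line $D'$ and there is no such member}.
\end{cases}
\]
The last two cases are distinguished by whether $\XC^D$ vanishes on the two edges in question. We claim that
\begin{equation}\label{eq:lift}
\VC^D=\Bigl\{y\in\bigoplus_{j\ge1}\ZC_j\colon\omega(y)\text{ is the projection of a vector of }\WC^D\Bigr\}.
\end{equation}
The inclusion $\subseteq$ follows from (a). By (b), every vector of $\WC^D$ comes from a vector of $\VC^D$. It remains to show that $\ZC_j\cap\ker\beta_j\subseteq\VC^D$.

Suppose that some member of $\mathcal C$ has a nonzero boundary in a direction $D'$ at $j$. Apply (b) twice, with choices that differ only at $j$, and subtract. By~\eqref{eq:diff}, this gives $\VC_j^{D'}\cap\ker\beta_j\subseteq\VC^D$. If that member has a two-edge link at $j$, it gives the same inclusion for $\overline{\VC}{}_j^{D'}$. If the projection is a plane, two directions occur at $j$, and Lemma~\ref{lm:tight}(2) applies. This proves~\eqref{eq:lift}.

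Each $(\ZC_j,\beta_j)$ is a piece, by Lemma~\ref{lm:tight}(3) or by induction. Lemma~\ref{lm:glue}(1), with summand $0$ retained, now shows that $(\VC^D,\beta)$ is a piece. We make at most one recursive call for each $Y_j$, and these are disjoint proper subsets of $Y$. So there are $O(|Y|)$ calls in total.
\end{proof}

\subsection{Every Circuit Has Few Exceptional Pieces}

Consider an instance of Problem~\ref{pr:main} in which $\VC$ is represented as a star. Call a subspace $\UC\subseteq\VC_j$ \emph{neutral} if $\Psi$ vanishes on $\UC\cap\ker\beta_j$. On a neutral subspace, $\Psi y$ is a linear function of $\beta_jy$.

By Lemma~\ref{lm:tight}(2), if $\VC_j$ is not neutral, then $\VC_j^D$ is neutral for at most one direction $D$. Hence there is a largest neutral space among
\[
\{0\},\qquad\VC_j^D,\qquad\overline{\VC}{}_j^D,\qquad\VC_j,
\]
where $D$ ranges over the directions. Denote it by $\UC_j$. By Proposition~\ref{prop:atoms} and Lemma~\ref{lm:tight}, $(\UC_j,\beta_j)$ is a piece, and it is computable in polynomial time. It contains every atom of $\VC_j$ whose boundary lies in $\beta_j\UC_j$.

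\begin{proposition}\label{prop:few}
For every circuit $z$ of $\VC$, we have $z_j\in\UC_j$ for all but at most $4k\Delta$ indices $j$.
\end{proposition}

\begin{proof}
If $\omega(z)=0$, then $z$ is supported in one piece. So assume $\omega(z)\ne0$, and let $z_j\notin\UC_j$. Then $z_j$ is a link, with boundary in some direction $D$. We find a link $z_j'$ with
\[
\beta_jz_j'=\beta_jz_j,\qquad\beta_j\LC(z_j')\subseteq\beta_j\LC(z_j),\qquad\Psi z_j'\ne\Psi z_j.
\]
If $\VC_j^D$ is not neutral, then by~\eqref{eq:diff} two atoms with boundary $\beta_jz_j$ have different weights, and one of them serves as $z_j'$.

If $\VC_j^D$ is neutral, then $z_j\notin\VC_j^D$. So $z_j$ is not an atom, and $\beta_j\LC(z_j)=\HC_3$. Also, $\overline{\VC}{}_j^D$ contains $z_j$, so it is not neutral. Hence two links with boundary $\beta_jz_j$ have different weights, and one of them serves as $z_j'$.

By Lemma~\ref{lm:glue}(2), replacing any set of the $z_j$ by the $z_j'$ gives a circuit of $\VC$. Suppose that there are more than $4k\Delta$ exceptional indices. Then more than $2\Delta$ of the integer vectors $\Psi z_j'-\Psi z_j$ are nonzero and have the same sign in one coordinate. Replacing these parts changes that coordinate of the weight by more than $2\Delta$. This contradicts the bound on the weights of circuits.
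\end{proof}

\section{Replacing a Piece by a Planar Network}\label{sec:planar}

For $1\le q<\nu$, the \emph{web} is the $q\times(\nu-q)$ grid with rows directed leftwards and columns directed downwards. It has a source at the start of each row and a sink at the end of each column. The sources $1,\dots,q$ and the sinks $q+1,\dots,\nu$ lie in this cyclic order on the outer boundary. Write $[q]=\{1,\dots,q\}$.

The next theorem combines the parametrization of the positive tropical Grassmannian~\cite{SW05} with its equality to the positive Dressian~\cite{SW21,ALS}.

\begin{theorem}[Speyer and Williams; Arkani-Hamed, Lam and Spradlin]\label{th:web}
Let $\rho\colon\binom{[\nu]}{q}\to\RR$. Suppose that, for every $(q-2)$-set $S$ and all $a<b<c<d$ outside $S$,
\begin{equation}\label{eq:plucker}
\rho(Sac)+\rho(Sbd)=\min\{\rho(Sab)+\rho(Scd),\ \rho(Sad)+\rho(Sbc)\}.
\end{equation}
Then the arcs of the web can be given real costs such that, for every $I$, the minimum cost of vertex-disjoint paths from $[q]\setminus I$ to $I\setminus[q]$ equals $\rho(I)-\rho([q])$.
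\end{theorem}

Let $(\UC,\beta)$ be a piece. Let $f$ be a separable convex function that is integer-valued on integer vectors and bounded below. For integral $\xi\in\beta\UC$, put
\[
h(\xi)=\min\{f(y)\colon y\in\UC\text{ integral},\ \beta y=\xi\}.
\]

\begin{lemma}\label{lm:gadget}
Fix $K\ge1$, and let $\Xi$ be the set of integral $\xi\in\beta\UC$ with all entries at least $-K$. There is a piece $(\UC',\beta')$ with $O(1)$ coordinates and $\beta'\UC'=\beta\UC$, together with integer bounds and linear costs, such that:
\begin{enumerate}
\item the integral vectors within the bounds have boundaries in $\Xi$, and their minimum cost at $\xi\in\Xi$ is $h(\xi)$ plus a constant;
\item the piece is the space of flows on a graph with free terminals, and also the tension space of a graph with terminals, some of which may be identified.
\end{enumerate}
The costs can be computed in polynomial time from the values of $h$ on $\Xi$. They have bounded denominators and magnitude $O(\max_\Xi|h|)$.
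\end{lemma}

\begin{proof}
We first show that, whenever the left-hand side is defined,
\begin{equation}\label{eq:exchange}
h(x+2e_t)+h(x+e_i+e_j)\ge h(x+e_t+e_i)+h(x+e_t+e_j).
\end{equation}
This is trivial if $t\in\{i,j\}$. Otherwise let $y,y'$ attain the two values on the left. A conformal decomposition of $(y-y',\,2e_t-e_i-e_j)$ in the graph of $\beta$ contains a circuit $(z,e_t-e_i)$. Separable convexity gives $f(y-z)+f(y'+z)\le f(y)+f(y')$, which proves~\eqref{eq:exchange}.

If $\beta\UC=\{0\}$, use no coordinates. If $\beta\UC$ is a line, then $h$ is convex on it by~\eqref{eq:exchange}. Use $2K$ coordinates of range one, with the successive increments of $h$ as costs, and let their sum determine the boundary. These are parallel arcs for flows, and a path for tensions.

Now let $\beta\UC=\HC_3$. Put $q=3K$ and $\nu=3q$, and split $[\nu]$ into three consecutive intervals $I_1,I_2,I_3$ of length $q$. For a $q$-set $I$, define
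\[
\rho(I)=h\bigl(|I\cap I_1|-K,\ |I\cap I_2|-K,\ |I\cap I_3|-K\bigr).
\]
Among $a<b<c<d$, two consecutive ones lie in the same interval. Exchanging them shows that the left-hand side of~\eqref{eq:plucker} equals one of the terms on the right. By~\eqref{eq:exchange}, it is at most the other term. So Theorem~\ref{th:web} applies.

Split each grid vertex into an arc, give all arcs capacity one, and identify the boundary vertices of each $I_i$ to a single terminal. The network stays planar and acyclic, with its terminals on the outer face. Its integer flows are the families of vertex-disjoint paths. The net inflow at the terminals is $(|I\cap I_1|-q,\,|I\cap I_2|,\,|I\cap I_3|)$. Translating by one integer flow with net inflow $(K-q,K,K)$ gives Part~1.

Draw the network in a disc with the terminals on its boundary. Flows conserved at the inner vertices are exactly the differences of potentials on the regions. The net inflows at the terminals are the differences between the three regions that meet the boundary circle. This gives Part~2.

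To find the costs, enumerate the choices of an optimal path family for every $I$. There are $O(1)$ choices. Each gives a linear system with a fixed coefficient matrix, whose right-hand sides are differences of values of $h$. A basic solution of a feasible system has the required size.
\end{proof}

\section{The Algorithm}\label{sec:algo}

\subsection{Reduction to Flow Spaces}

\begin{proposition}\label{prop:algo}
Problem~\ref{pr:main} can be solved in deterministic polynomial time with an oracle for its instances on flow spaces. These instances have the same $k$ and $\Delta$, and their costs are bounded by $\poly(|E|)\cdot(1+\norm{p})$.
\end{proposition}

\begin{proof}
The algorithm generates candidates and returns the best feasible one. So we may assume that the instance is feasible. Apply Proposition~\ref{prop:prox} and translate $y^0$ to the origin. Some optimal solution $y^*$ is now a sum of at most $K$ circuits, and we intersect the bounds with $[-K,K]$. The case $|E|=1$ is trivial.

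Suppose that $\VC$ is disconnected. Solve each component recursively for every weight in $\{-K\Delta,\dots,K\Delta\}^k$. Since $y^*$ is nonzero on at most $K$ components, it suffices to try all combinations of at most $K$ of these solutions.

Suppose now that $\VC$ is connected. Compute the star of Proposition~\ref{prop:star}(1) and the spaces $\UC_j$. Write $\Psi y=\ell_j(\beta_jy)$ for $y\in\UC_j$, with $\ell_j$ linear. By Lemma~\ref{lm:glue}(1), $\norm{\omega(y^*)}\le K$.

{\bf 1. Tables for the pieces.} For each piece $j$ and each root $\delta$, fix an atom $a_{j,\delta}$ with boundary $\delta$. Let $z$ be a circuit of $\VC$. If $\beta_jz_j=\delta$, replacing $z_j$ by $a_{j,\delta}$ gives a circuit, so $\norm{\Psi z_j-\Psi a_{j,\delta}}\le2\Delta$. If $\beta_jz_j=0$, then $z_j=0$ or $z_j=z$, so $\norm{\Psi z_j}\le\Delta$. Summing over at most $K$ circuits, we obtain a list of $O(1)$ pairs $(\xi,g')$ that contains $(\beta_jy_j^*,\Psi y_j^*)$.

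For each pair, find a cheapest integral $y_j\in\VC_j$ within the bounds that has $\beta_jy_j=\xi$ and $\Psi y_j=g'$. After an integer translation, this is an instance of Problem~\ref{pr:main} on $\ker\beta_j\subseteq\RR^{Y_j}$, because the circuits of $\ker\beta_j$ are circuits of $\VC$. These are the only recursive calls in the connected case.

{\bf 2. The reduced problem.} Let $\mu=(2K|E|+2)\norm{p}+1$. Let $f(y)$ be $p^\top y$ plus $\mu$ times the $\ell_1$-distance from $y$ to the box $[l,u]$. Every integer vector outside the box has a larger value of $f$ than every vector in the box. Define $h_j$ from $\UC_j$ and the restriction of $f$ to $Y_j$, as in Section~\ref{sec:planar}. Its values on the corresponding set $\Xi_j$ are computed by linear programming, and they are $O(\mu|E|)$.

Enumerate the sets $J$ of at most $4k\Delta K$ pieces, together with a table entry $y_j$ for every $j\in J$. For each choice, solve
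\begin{equation}\label{eq:reduced}
\begin{gathered}
\min\sum_{j\notin J}h_j(\xi_j)\quad\text{subject to}\quad(\xi_j)\in\WC,\qquad\sum_{j\notin J}\ell_j(\xi_j)=g-\sum_{j\in J}\Psi y_j,\\
\xi_j=\beta_jy_j\ \ (j\in J),\qquad\xi_j\in\Xi_j\ \ (j\notin J).
\end{gathered}
\end{equation}
Completing a solution by minimizers of the $h_j$ gives an integral $y\in\VC$ with $\Psi y=g$. By Proposition~\ref{prop:few}, one of the choices has $J=\{j\colon y_j^*\notin\UC_j\}$ and uses the entries for the pairs $(\beta_jy_j^*,\Psi y_j^*)$. For this choice, $f(y)\le p^\top y^*$. So $y$ lies in the box and is optimal.

{\bf 3. Solving the reduced problem.} If the center is small, enumerate the $O(1)$ possible vectors $(\xi_j)$. Otherwise, replace each piece $j\notin J$ by the piece of Lemma~\ref{lm:gadget}, and each piece $j\in J$ by the zero space. Let $\VC'$ be their gluing to $\WC$. It is a flow space if $\WC$ is of flow type, and a tension space if $\WC$ is of tension type.

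Find an integral vector with the prescribed boundaries on $J$, ignoring the bounds and weights, and discard the choice if there is none. Translating by this vector turns~\eqref{eq:reduced} into a problem over $\VC'$, with the weight map
\[
\Psi'y'=\sum_{j\notin J}\ell_j(\beta_j'y_j').
\]

We check the bound on circuits. Let $z'$ be a circuit of $\VC'$. If $\omega(z')=0$, its weight is zero. Otherwise, replace each nonzero $z_j'$ by an atom of $\VC_j$ with the same boundary. By Lemma~\ref{lm:glue}(2), applied first to $\VC'$ and then to $\VC$, the result is a circuit $z$ of $\VC$. These atoms lie in the spaces $\UC_j$, so $\Psi'z'=\Psi z$. Thus $\Psi'z'$ is integral and $\norm{\Psi'z'}\le\Delta$.

Express $\Psi'$ in the coordinates of a basis of $\VC'$, and clear the bounded denominators of the costs. This gives an instance of Problem~\ref{pr:main}. We solve it by Proposition~\ref{prop:base} for a tension space, and by the oracle for a flow space.

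{\bf 4. Running time.} The work outside the recursive calls is polynomial. The recursion has depth $O(\log|E|)$, because the size halves at least every second level. The total size of the instances grows by a constant factor per level. So there are polynomially many calls. Every recursive call uses a restriction of $p$, which gives the stated bound on the costs.
\end{proof}

\subsection{Proofs of Theorems~\ref{th:main} and~\ref{th:reduction}}\label{sec:final}

We reduce \eqref{eq:ILP} to Problem~\ref{pr:main} as in~\cite{Aprile}. The exceptional rows and columns are found by enumeration and TU testing. If the linear relaxation is infeasible, we stop. If it is unbounded, it suffices to solve the program with $c=0$.

Otherwise let $x^*$ be an optimal solution of the relaxation. By Cook et al.~\cite{Cook}, a feasible program has an optimal solution $x$ with $\norm{x-x^*}\le n\Delta$. Within this box, enumerate the polynomially many values of the $k$ exceptional variables and of the $k$ exceptional rows.

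Let $A_0$ be the remaining TU matrix, and let $A_1$ be the exceptional rows restricted to the remaining variables. Put $\VC=\{(x,A_0x)\}$ and $\Psi(x,A_0x)=A_1x$. The space $\VC$ is regular. The box and the inequalities given by $A_0$ become bounds on its coordinates. By Cramer's rule, each coordinate of the weight of a circuit is zero or, up to sign, a subdeterminant of $A$. So we obtain instances of Problem~\ref{pr:main} with $\norm{p}\le\norm{c}$.

Theorem~\ref{th:reduction} now follows from Proposition~\ref{prop:algo}. For Theorem~\ref{th:main}, answer the oracle calls by Proposition~\ref{prop:base}, repeating each call so that the total failure probability is at most $1/2$. \qed

\appendix
\section{Omitted Proofs}

\subsection{Proof of Lemma~\ref{lm:span}}\label{app:span}

Fix a basis $B$, and let $z_b$, $b\in B$, be the preimages of the unit vectors. Join $b$ and $b'$ if the supports of $z_b$ and $z_{b'}$ meet. This graph is connected, because $\VC$ is connected.

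Let $b_0,\dots,b_s$ be an induced path. Choose a coordinate $e_i$ in $\supp z_{b_{i-1}}\cap\supp z_{b_i}$. It lies in no other support along the path. So the vectors of $\VC$ that vanish on $B\setminus\{b_0,\dots,b_s\}$ and at $e_1,\dots,e_s$ form a line. This line is spanned by a circuit $\sum_i\lambda_iz_{b_i}$ with all $\lambda_i\ne0$.

For Part~1, take a shortest path from the set $\{b'\colon t(z_{b'})\ne0\}$ to a given $b$. Its circuit has $t\ne0$. By induction on the length of the path, $z_b$ lies in the span of such circuits.

For Part~2, we may assume that all $\beta z_b$ lie in $D_1\cup D_2$. Both lines contain nonzero values, because $\beta$ is onto. Take a shortest path between indices with nonzero values in $D_1$ and in $D_2$. Its inner vertices have $\beta z_{b_i}=0$, so its circuit is mapped outside $D_1\cup D_2$. \qed

\subsection{Proof of Proposition~\ref{prop:base}}\label{app:base}

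Use the coordinates of a basis as variables. The bounds then form a TU system. Its matrix is the transpose of a network matrix for a tension space, and a network matrix for a flow space. The equations $\Psi y=g$ add $2k$ inequalities, whose coefficients are weights of circuits.

Consider a nonsingular square submatrix of the whole system. It contains at most $k$ of the added rows. Pivoting on a maximal nonsingular block of its TU rows leaves a matrix of order at most $k$, whose entries are coordinates of weights of circuits. So the system is totally $(k!\,\Delta^k)$-modular.

By~\cite[Theorem~1]{Aprile}, \eqref{eq:ILP} is solvable in polynomial time when its subdeterminants are bounded by a constant and its matrix becomes the transpose of a network matrix after deleting a constant number of rows and columns. This settles tension spaces.

For a flow space, Proposition~\ref{prop:prox} lets us assume that the bounds lie in $[-K,K]$. Written in a basis, $\Psi$ has entries of absolute value at most $\Delta$. Shift the lower bounds to zero and split the arcs into parallel arcs of capacity one. Let $d_v$ be the resulting prescribed net inflow at $v$.

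Form a bipartite graph with one node for each arc on one side, and $d_v+\operatorname{outdeg}(v)$ copies of each vertex $v$ on the other. Join each arc to the copies of its two ends. A perfect matching gives a feasible flow, which uses the arcs matched to their heads, and every feasible integer flow arises in this way.

Combine the cost and the $k$ weights into one integer weight, using them as digits in a polynomially large base. For every possible cost, search for a perfect matching of the prescribed combined weight. This takes randomized time polynomial in the size of the graph and of the weights written in unary~\cite{MVV,CGM}. \qed

\subsection{Proof of Corollary~\ref{cor:gap}}\label{app:gap}

Let $\eta\ge0$ be an optimal dual solution of the relaxation, and put $s(x)=b-Ax$. Then $\lambda-c^\top x=\eta^\top s(x)$. By~\cite{Cook}, some optimal integer solution $\bar x$ has $s_i(\bar x)\le n^2\Delta^2$ whenever $\eta_i>0$.

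Guess the largest value $\theta$ of $\eta_i$ among the rows with $s_i(\bar x)>0$, taking $\theta=0$ if there is no such row. Since slacks are integers, $\theta\le\gamma$. Require equality in all rows with $\eta_i>\theta$. The matrix remains totally $\Delta$-modular and is $2k$-nearly totally unimodular. If $\theta=0$, every feasible integer point is optimal.

Otherwise put $\sigma=\varepsilon\theta/(mn^2\Delta^2)$. Let $\hat\eta_i=\lceil\eta_i/\sigma\rceil$ if $\eta_i\le\theta$, and $\hat\eta_i=0$ for the other rows. Minimize $\hat\eta^\top s(x)$ by Theorem~\ref{th:main}; the coefficients of this objective are polynomial in $n$, $m$ and $1/\varepsilon$. The minimizer $x$ satisfies
\[
\eta^\top s(x)\le\sigma\,\hat\eta^\top s(x)\le\sigma\,\hat\eta^\top s(\bar x)\le\gamma+\sigma mn^2\Delta^2\le(1+\varepsilon)\gamma.
\]
For the exact statement, a run with $\varepsilon=1$ gives a number $\gamma'\in[\gamma,2\gamma]$. A second run with $\varepsilon=1/(1+\gamma')$ has additive error below one. Its output is optimal, because $c$ is integral. \qed

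\begin{thebibliography}{99}

\bibitem{AF} M. Aprile and S. Fiorini. Regular matroids have polynomial extension complexity. \emph{Math. Oper. Res.} 47, 2022.

\bibitem{Aprile} M. Aprile, S. Fiorini, G. Joret, S. Kober, M.\,T. Seweryn, S. Weltge, and Y. Yuditsky. Integer programs with nearly totally unimodular matrices: the cographic case. \emph{SODA}, 2025. Full version: arXiv:2407.09477.

\bibitem{ALS} N. Arkani-Hamed, T. Lam, and M. Spradlin. Positive configuration space. \emph{Comm. Math. Phys.} 384, 2021.

\bibitem{AWZ} S. Artmann, R. Weismantel, and R. Zenklusen. A strongly polynomial algorithm for bimodular integer linear programming. \emph{STOC}, 2017.

\bibitem{Bludov} M. Bludov, D. Gribanov, M. Klimenko, A. Kupavskii, Z. L\'angi, V. Voronov, and A. Rogozin. On the vertices of Delta-modular polyhedra. arXiv:2506.12774, 2025.

\bibitem{CGM} P.\,M. Camerini, G. Galbiati, and F. Maffioli. Random pseudo-polynomial algorithms for exact matroid problems. \emph{J. Algorithms} 13, 1992.

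\bibitem{Cook} W. Cook, A.\,M.\,H. Gerards, A. Schrijver, and \'E. Tardos. Sensitivity theorems in integer linear programming. \emph{Math. Program.} 34, 1986.

\bibitem{DK} M. Dinitz and G. Kortsarz. Matroid secretary for regular and decomposable matroids. \emph{SIAM J. Comput.} 43, 2014.

\bibitem{EW} F. Eisenbrand and R. Weismantel. Proximity results and faster algorithms for integer programming using the Steinitz lemma. \emph{ACM Trans. Algorithms} 16, 2020.

\bibitem{FGH} S. Fiorini, J.\,P. Gollin, T. Huynh, S. Keil, O. Kwon, S. Oum, R. Sharma, and S. Weltge. Combinatorial optimization with bounded subdeterminants. arXiv:2611.13065, 2026.

\bibitem{FJWY} S. Fiorini, G. Joret, S. Weltge, and Y. Yuditsky. Integer programs with bounded subdeterminants and two nonzeros per row. \emph{J. ACM} 72, 2025.

\bibitem{Kober} S. Kober. Totally $\Delta$-modular IPs with two non-zeros in most rows. \emph{IPCO}, 2025.

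\bibitem{LEC} A. Lempel, S. Even, and I. Cederbaum. An algorithm for planarity testing of graphs. In \emph{Theory of Graphs}, Gordon and Breach, 1967.

\bibitem{McFarland} C. McFarland. Totally $\Delta$-modular tree decompositions of graphic matrices for integer programming. arXiv:2602.01499, 2026.

\bibitem{MVV} K. Mulmuley, U.\,V. Vazirani, and V.\,V. Vazirani. Matching is as easy as matrix inversion. \emph{Combinatorica} 7, 1987.

\bibitem{NNSZ} M. N\"agele, C. N\"obel, R. Santiago, and R. Zenklusen. Advances on strictly $\Delta$-modular IPs. \emph{IPCO}, 2023.

\bibitem{NSZ} M. N\"agele, R. Santiago, and R. Zenklusen. Congruency-constrained TU problems beyond the bimodular case. \emph{SODA}, 2022.

\bibitem{Oxley} J. Oxley. \emph{Matroid Theory}, 2nd ed. Oxford University Press, 2011.

\bibitem{Schrijver} A. Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.

\bibitem{Seymour} P.\,D. Seymour. Decomposition of regular matroids. \emph{J. Combin. Theory Ser. B} 28, 1980.

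\bibitem{SeymourPaths} P.\,D. Seymour. Disjoint paths in graphs. \emph{Discrete Math.} 29, 1980.

\bibitem{Shevchenko} V.\,N. Shevchenko. \emph{Qualitative Topics in Integer Linear Programming}. American Mathematical Society, 1997.

\bibitem{SW05} D. Speyer and L. Williams. The tropical totally positive Grassmannian. \emph{J. Algebraic Combin.} 22, 2005.

\bibitem{SW21} D. Speyer and L. Williams. The positive Dressian equals the positive tropical Grassmannian. \emph{Trans. Amer. Math. Soc. Ser. B} 8, 2021.

\end{thebibliography}

\end{document}
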